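\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[mathcal]{euscript}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{The Boolean spectrum of tame and wild algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{Thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{probl}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Clop}{\operatorname{Clop}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\mmod}{\operatorname{mod}}
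\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\PSpc}{\operatorname{PSpc}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\two}{\mathbf 2}
\newcommand{\PS}{\mathbf{PS}}
\newcommand{\free}{k\langle x,y\rangle}
\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}\def\D{\mathcal D}
\def\N{\mathcal N}\def\X{\mathcal X}
\def\bfB{\mathbf B}\def\bfC{\mathbf C}\def\bfD{\mathbf D}\def\bfe{\mathbf e}
\def\bfP{\mathbf P}\def\bfS{\mathbf S}\def\bfU{\mathbf U}
\def\bbC{\mathbb C}\def\bbN{\mathbb N}\def\frc{\mathfrak c}
\def\a{\alpha}\def\b{\beta}\def\la{\lambda}\def\p{\phi}
\def\Ga{\Gamma}\def\La{\Lambda}\def\Om{\Omega}

\begin{document}

\keywords{Boolean spectrum, pure-injective module, representation type,
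  spectral category, superdecomposable module}

\subjclass[2020]{16G60 (primary), 03C60, 06E10, 16D70, 18E10 (secondary)}

\begin{abstract}
  Krause classified the essentially closed subcategories of a
  Grothendieck category by a complete Boolean lattice. We give a sharp
  bound for this lattice and determine its structure for the purity
  category of a finite dimensional algebra over an algebraically closed
  field. All wild algebras give the same universal lattice, and this
  solves Krause's realisation problem. For a tame algebra the lattice
  is a product of a power set and copies of the Cohen algebra. Along
  the way, Ziegler's criterion for the existence of superdecomposable
  modules is extended to all algebras of countable dimension, and it is
  shown that every wild algebra has an undecidable theory of modules.
\end{abstract}

\maketitle

\section{Introduction}

A full subcategory of a Grothendieck category $\A$ is \emph{essentially
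closed} if it is closed under coproducts, subobjects, and essential
extensions. Krause showed that these subcategories form a complete
Boolean lattice $\bfS(\A)$, namely the lattice of localising
subcategories of the spectral category of Gabriel and Oberst
\cite[Theorem~3.3]{Kr2024}. Its Stone space $\Spc\A$ is the
\emph{Boolean spectrum} of $\A$. For the purity category of a ring $\La$
one obtains a lattice
\[\PS(\La):=\bfS(\bfP(\Mod\La))\cong\Clop(\PSpc\La)\]
which classifies the classes of $\La$-modules that are closed under
direct sums, pure submodules, and pure-injective envelopes
\cite[Theorem~6.6]{Kr2024}. The decompositions of a pure-injective
module $X$ are governed by a principal ideal $\bfD(X)$ of $\PS(\La)$.

These theorems do not say what the lattice is. When there are no
superdecomposable pure-injective modules, it is the power set of the set
$\Ind\La$ of indecomposable pure-injectives. Little was known beyond
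that case, and Krause asks whether every complete Boolean lattice is of
the form $\bfD(X)$ over a given wild algebra
\cite[Problem~6.10]{Kr2024}. Taken literally this fails, because
$\PS(\La)$ is a set. So the task is to find the lattices that do occur.

In this work we make the classification explicit. Write $\two^\a$ for
the power set of a cardinal $\a$, write $\bfC$ for the Cohen algebra,
and set $\frc=2^{\aleph_0}$. For an infinite cardinal $\kappa$ let
\[\bfU_\kappa:=\prod_L L^{2^\kappa},\]
where $L$ runs through the isomorphism classes of complete Boolean
lattices having a dense subset of cardinality at most $\kappa$. If $\A$
has a set of generators with at most $\kappa$ morphisms between them,
then $\bfS(\A)$ is a principal ideal of $\bfU_\kappa$
(Proposition~\ref{pr:bound}). Our main result shows that every wild
algebra attains this bound.

\begin{Thm}[Theorems~\ref{th:tame} and \ref{th:wild}]
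  Let $\La$ be a finite dimensional algebra over an algebraically closed
  field of cardinality $\kappa$.
  \begin{enumerate}
  \item If $\La$ is wild, then $\PS(\La)\cong\bfU_\kappa$ and
    $|\Ind\La|=2^\kappa$.
  \item If $\La$ is tame, then $\PS(\La)\cong\two^\a\times\bfC^\b$ for
    some cardinals $\a,\b\le\kappa^{\aleph_0}$.
  \end{enumerate}
\end{Thm}

Thus a complete Boolean lattice occurs as $\bfD(X)$ over a wild algebra
if and only if it is a product of at most $2^\kappa$ lattices, each with
a dense subset of cardinality at most $\kappa$. Over an uncountable
field the Boolean spectrum detects the representation type, and over
$\bbC$ there are just four possibilities: $\two^n$ with $n$ finite,
$\two^\frc$, $\two^\frc\times\bfC^\frc$, and $\bfU_\frc$
(Corollary~\ref{co:complex}). In particular, a complex algebra is tame if
and only if it has at most $\frc$ indecomposable pure-injective modules.

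The two middle cases are separated by the width of the lattice of pp
formulas. Ziegler proved that a superdecomposable pure-injective module
can only exist if this width is undefined, and he proved the converse
for countable rings \cite{Zi1984}. Because of this restriction, the
existence of such modules over wild algebras \cite{GP2016,Pa2019} and
over tubular algebras \cite{HP2015} was established for countable
fields. Over arbitrary fields there are results for special classes,
including strictly wild algebras \cite{Pr1988} and string algebras
\cite{Pu2008,Sa2026}. We remove the restriction on the field.

\begin{Thm}[Theorem~\ref{th:width}]
  Let $\La$ be a countable ring, or an algebra of countable dimension
  over an arbitrary field. If the width of $\La$ is undefined, then
  $\two^\frc\times\bfC^\frc$ is a principal ideal of $\PS(\La)$, so there
  is a superdecomposable pure-injective module. If in addition $\La$ is
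  countable, then $\PS(\La)\cong\two^\frc\times\bfC^\frc$.
\end{Thm}

The definition of wildness concerns only finite dimensional modules,
whereas we need to control the morphisms between arbitrary ones. So we
prove that every wild algebra receives an embedding of $\Mod\free$ which
is full up to a nilpotent ideal (Theorem~\ref{th:embedding}). This has a
further consequence, conjectured by Prest \cite[p.~350]{Pr1988} and
proved by Gregory and Prest for finitely controlled wild algebras
\cite{GP2016}.

\begin{Thm}[Theorem~\ref{th:undecidable}]
  Every wild algebra over an algebraically closed field has an
  undecidable theory of modules.
\end{Thm}

The paper is organised as follows. In \S\ref{se:lattice} we establish
the general bound and study restriction and base change. The results on
superdecomposable modules are in \S\ref{se:super}, and tame algebras are
treated in \S\ref{se:tame}. The embedding is constructed in
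\S\ref{se:embedding}, which is independent of the preceding sections,
and it is applied in \S\ref{se:wild}.

\section{The lattice of essentially closed subcategories}\label{se:lattice}

We collect some tools for computing $\bfS(\A)$. For the standard facts
about Boolean lattices we refer to \cite{Ko1989}.

\subsection*{Bounded lattices}

Let $L$ be a complete Boolean lattice. A set of non-zero elements is
\emph{dense} if every non-zero element of $L$ lies above one of them,
and the \emph{density} of $L$ is the least cardinality of a dense set.
Any maximal family of pairwise disjoint non-zero elements decomposes $L$
into the product of the corresponding principal ideals. The \emph{Cohen
algebra} $\bfC$ is the unique non-trivial atomless complete Boolean
lattice of countable density. So the complete Boolean lattices of
countable density are the $\two^\a\times\bfC^\b$ with $\a\le\aleph_0$
and $\b\le 1$.

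Let $\kappa$ be an infinite cardinal. We call $L$
\emph{$\kappa$-bounded} if it is a product of at most $2^\kappa$
complete Boolean lattices of density at most $\kappa$. A lattice of
density at most $\kappa$ is the completion of a Boolean lattice with at
most $\kappa$ elements, so there are at most $2^\kappa$ isomorphism
classes of them. Hence $\bfU_\kappa$ is $\kappa$-bounded. Note that
$\bfU_{\aleph_0}\cong\two^\frc\times\bfC^\frc$.

\begin{lem}\label{le:absorb}
  The $\kappa$-bounded lattices are, up to isomorphism, the principal
  ideals of $\bfU_\kappa$. If such a lattice has a principal ideal
  isomorphic to $\bfU_\kappa$, then it is itself isomorphic to
  $\bfU_\kappa$.
\end{lem}
\begin{proof}
  A principal ideal of a $\kappa$-bounded lattice is a direct factor and
  is again $\kappa$-bounded. Also, $\bfU_\kappa\times L\cong\bfU_\kappa$
  for each $\kappa$-bounded $L$, by counting factors. Both assertions
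  follow.
\end{proof}

\subsection*{Support}

Let $\A$ be a Grothendieck category and $P\colon\A\to\Spec\A$ the
canonical functor to its spectral category. The support
$\supp(M)\in\bfS(\A)$ of an object $M$ is the localising subcategory
generated by $P(M)$. It vanishes only for $M=0$, it takes coproducts to
joins, and it does not change on passing to an injective envelope
$E(M)$. Every element of $\bfS(\A)$ is the support of an object; see
\cite[\S3]{Kr2024}.

We call $M$ and $N$ \emph{orthogonal} if they have no isomorphic
non-zero subobjects. This means that $P(M)$ and $P(N)$ have no common
non-zero summand, equivalently that $\supp(M)\wedge\supp(N)=0$. It
follows that the supports of the non-zero subobjects of $M$ are dense in
\[\bfD(M):=\{u\in\bfS(\A)\mid u\le\supp(M)\}.\]
The support of a uniform object is an atom. For an injective object $X$
we have by \cite[Theorem~4.5]{Kr2024} an isomorphism
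\begin{equation}\label{eq:centre}
  \bfD(X)\cong\bfB(\End(X)/J(\End(X))),
\end{equation}
where $\bfB$ denotes the lattice of central idempotents and $J$ the
Jacobson radical.

\begin{lem}\label{le:compare}
  Let $M$ and $M'$ be objects in two Grothendieck categories. Suppose
  that $N\mapsto N'$ sends non-zero subobjects of $M$ to non-zero
  subobjects of $M'$, that it preserves and reflects orthogonality, and
  that each non-zero subobject of $M'$ contains a copy of some $N'$.
  Then $\bfD(M)\cong\bfD(M')$.
\end{lem}
\begin{proof}
  Let $(x_i)_{i\in I}$ be a dense family in a complete Boolean lattice
  $L$. For $H\subseteq I$ let $H^\perp$ consist of all $i$ with
  $x_i\wedge x_h=0$ for all $h\in H$. Then
  $u\mapsto\{i\mid x_i\le u\}$ identifies $L$ with the lattice of
  subsets $H$ satisfying $H=H^{\perp\perp}$. Apply this to the families
  $(\supp(N))$ and $(\supp(N'))$.
\end{proof}

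\begin{prop}\label{pr:bound}
  Suppose that $\A$ has a set of generators with at most $\kappa$
  morphisms between them. Then $\bfS(\A)$ is $\kappa$-bounded.
\end{prop}
\begin{proof}
  A subobject of a generator is determined by the morphisms from
  generators that factor through it. So the generators have at most
  $2^\kappa$ quotients altogether. Every non-zero object contains a
  non-zero such quotient. Hence $\bfS(\A)$ is a product of at most
  $2^\kappa$ lattices $\bfD(G/U)$ with $G$ one of the generators. Each
  non-zero subobject of $G/U$ contains the non-zero image of a composite
  $G'\to G\to G/U$, with $G'$ another one. Thus $\bfD(G/U)$ has density
  at most $\kappa$.
\end{proof}

\subsection*{Functor categories}

For an essentially small preadditive category $\C$ let $\Mod\C$ denote
the category of covariant additive functors from $\C$ to abelian groups.
Choose a skeleton of $\C$. Then we may regard $M\in\Mod\C$ as the module
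$\bigoplus_C M(C)$ over the ring or algebra which is obtained from
$\bigoplus_{C,C'}\Hom(C,C')$ by adjoining a unit. This does not affect
subobjects, quotients, or morphisms. In particular, it does not affect
$\bfD(M)$, by Lemma~\ref{le:compare}.

The purity category of a ring $\La$ is $\Mod\C$ for
$\C=\mmod(\La^\op)$, the category of finitely presented left modules.
The assignment $X\mapsto X\otimes_\La-$ identifies the pure-injective
right $\La$-modules with its injective objects; see
\cite[\S6]{Kr2024}. So $\PS(\La)$ is $\kappa$-bounded when
$|\La|\le\kappa$.

\begin{lem}\label{le:restrict}
  Let $\X\subseteq\C$ be a full subcategory and let $\Phi$ be the right
  adjoint of the restriction functor $\Mod\C\to\Mod\X$.
  \begin{enumerate}
  \item For $N\in\Mod\X$ we have $\bfD(N)\cong\bfD(\Phi E(N))$.
  \item If no non-zero subobject of $M\in\Mod\C$ vanishes on $\X$, then
    $E(M)\cong\Phi E(M|_\X)$, and therefore $\bfD(M)\cong\bfD(M|_\X)$.
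  \end{enumerate}
\end{lem}
\begin{proof}
  The functor $\Phi$ is fully faithful, and it preserves injectives
  since restriction is exact. So (1) follows from \eqref{eq:centre}. The
  inclusion $M|_\X\to E(M|_\X)$ corresponds to a morphism
  $M\to\Phi E(M|_\X)$. Its kernel vanishes on $\X$ and is therefore
  zero. By adjunction, a non-zero subobject of $\Phi E(M|_\X)$ has a
  non-zero restriction. That restriction meets $M|_\X$, so the subobject
  meets $M$.
\end{proof}

\subsection*{Base change}

Every countable subset of a field $k$ lies in a countable elementary
subfield. In the proof below, the use of elements of minimal length
follows Shock's treatment of polynomial rings \cite{Sh1972}.

\begin{prop}\label{pr:base}
  Let $k_0$ be an elementary subfield of $k$ and $M$ a module over a
  $k_0$-algebra $R$. Then $\bfD(M)\cong\bfD(M\otimes_{k_0}k)$, where
  $M\otimes_{k_0}k$ is viewed as a module over $R\otimes_{k_0}k$.
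\end{prop}
\begin{proof}
  First observe that each finitely generated subextension $K/k_0$ has a
  valuation $v$ which is trivial on $k_0$ and has residue field $k_0$.
  Indeed, $k/k_0$ is separable, so $K$ is the function field of a smooth
  affine $k_0$-variety. This variety has a point over $k$, and hence one
  over $k_0$. The local ring at that point embeds into a power series
  ring over $k_0$, and the lexicographic order on monomials gives $v$.
  It follows that each finite dimensional $k_0$-subspace of $K$ has a
  basis whose members have distinct values.

  We apply Lemma~\ref{le:compare} to $N\mapsto N\otimes k$. Orthogonality
  is clearly reflected. It is preserved because the $R$-module
  $N\otimes k$ is a coproduct of copies of $N$ and so has the same
  support.

  Now take a non-zero submodule of $M\otimes k$ and choose in it a
  non-zero element $x=\sum_{j=1}^n m_j\otimes\la_j$ with $n$ minimal.
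  Let $K$ be generated by the $\la_j$. After a change of basis we have
  $v(\la_1)<\dots<v(\la_n)$. If $m_1r=0$ for some $r\in R$, then $xr=0$
  by minimality. So for $N=m_1R$ there is a well defined morphism
  \[\p\colon N\otimes K\longrightarrow M\otimes K,\qquad
    m_1r\otimes\mu\longmapsto xr\mu.\]
  Write a non-zero element of $N\otimes K$ as
  $z=\sum_i n_i\otimes\mu_i$ with $n_1\neq0$ and
  $v(\mu_1)<v(\mu_2)<\cdots$. Then $\p(z)$ is the sum of
  $n_1\otimes\la_1\mu_1$ and of tensors whose second factors have larger
  value. Thus $\p(z)\neq0$. Extending scalars from $K$ to $k$ embeds
  $N\otimes k$ into the given submodule.
\end{proof}

\section{Superdecomposable modules}\label{se:super}

A non-zero injective object is \emph{superdecomposable} if it has no
indecomposable summand, equivalently no uniform subobject. Its support
may nevertheless be an atom. We show that a countable module without
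uniform submodules always has many quotients with atomless support.

\subsection*{A Cantor set of quotients}

The following construction is related to Ziegler's construction of
superdecomposable types \cite[\S7]{Zi1984}. The conclusion is
reminiscent of Glimm's theorem for operator algebras \cite{Gl1961}.

\begin{prop}\label{pr:cantor}
  Let $M\neq0$ be a countable $R$-module without uniform submodules.
  There are quotients $M_Z$ of $M$, indexed by the non-empty closed
  subsets $Z\subseteq\{0,1\}^\bbN$, with the following properties.
  \begin{enumerate}
  \item If $Z$ is a singleton, then $M_Z$ is uniform.
  \item If $Z$ and $Z'$ are disjoint, then $M_Z$ and $M_{Z'}$ are
    orthogonal.
  \item If $Z$ is perfect, then $\bfD(M_Z)\cong\bfC$.
  \end{enumerate}
\end{prop}
\begin{proof}
  A \emph{condition} is a pair $p=(U,x)$, given by a submodule
  $U\subseteq M$ and an element $x\in M$, such that $(xR+U)/U$ is
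  non-zero and has no uniform submodule. A condition $(U',x')$
  \emph{refines} $p$ if $U\subseteq U'$ and $x'\in xR$. We say that $p$
  \emph{kills} $m\in M$ if $m\in U$, and that $p$ \emph{keeps} $m$ if
  $x\in mR+U$. These two properties exclude each other and pass to
  refinements. If one of them holds, then $p$ \emph{decides} $m$.

  Each $p$ has a refinement which decides a given $m$. Indeed, if the
  images of $xR$ and $mR$ in $M/U$ meet non-trivially, we replace $x$ by
  an element of $xR$ with non-zero image in their intersection.
  Otherwise we take $(U+mR,x)$.

  Each $p$ can also be \emph{split}. Choose $x_0,x_1\in xR$ which
  generate independent non-zero submodules of $M/U$, and set
  $p^i=(U+x_{1-i}R,x_i)$ for $i=0,1$. These are refinements of $p$. If
  $p$ keeps $m$, there are $r_i\in R$ with $mr_i-x_i\in U$, and then
  \begin{equation}\label{eq:split}
    p^i\text{ keeps }mr_i\text{ and kills }mr_{1-i}.
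  \end{equation}

  Consider a finite family $(p_s)$ of conditions, disjoint sets $S,T$ of
  indices, and elements $m,m'\in M$. We say that an element is
  \emph{killed on $S$} if it is killed by $p_s$ for all $s\in S$. We
  claim that after refining the $p_s$, either $m$ is killed on $S$ or
  both of the following hold.
  \begin{enumerate}
  \item[(A)] There are $r\in R$ and $s\in S$ such that $mr$ is kept by
    $p_s$ and killed on $S\smallsetminus\{s\}$.
  \item[(B)] There is $r\in R$ such that either $mr$ is killed on $S$ and
    $m'r$ is kept by some $p_t$ with $t\in T$, or $m'r$ is killed on $T$
    and $mr$ is kept by some $p_s$ with $s\in S$.
  \end{enumerate}
  To see this, decide $m$ on $S$ and suppose that $p_s$ keeps it. Take
  $r_0$ from \eqref{eq:split} for $p_s$, and decide $mr_0$ on
  $S\smallsetminus\{s\}$. If it is killed there, we replace $p_s$ by
  $p_s^0$ and obtain (A). Otherwise we replace $p_s$ by $p_s^1$. Then the
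  indices in $S$ that keep $mr_0$ form a non-empty proper subset of those
  that keep $m$, and (A) follows by induction. For (B) we multiply $m$
  and $m'$ by the element from (A), so that $m$ is kept by $p_s$ and
  killed on $S\smallsetminus\{s\}$. Take again $r_0$ from
  \eqref{eq:split} and decide $m'r_0$ on $T$. Replace $p_s$ by $p_s^0$ if
  $m'r_0$ is killed on $T$, and by $p_s^1$ otherwise. This proves the
  claim.

  Enumerate $M=\{m_1,m_2,\dots\}$. We define conditions $p_s$ for all
  finite binary words $s$, starting from $(0,x)$ for some $x\neq0$.
  Given conditions for the words of length $n$, refine them finitely
  often, so that each of them decides $m_1,\dots,m_n$ and the claim holds
  for all $m,m'\in\{m_1,\dots,m_n\}$ and all disjoint
  $S,T\subseteq\{0,1\}^n$. Call the results $p_s$, and begin the next
  step with $p_s^0$ and $p_s^1$ for the words $s0$ and $s1$.

  For $\eta\in\{0,1\}^\bbN$ let $U_\eta$ be the submodule of elements
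  that are killed by $p_s$ for some initial segment $s$ of $\eta$. Its
  complement consists of the elements that are kept by some such $p_s$.
  Set
  \[M_Z:=M\Big/\bigcap_{\eta\in Z}U_\eta,\]
  and write $Z_n$ for the set of initial segments of length $n$ of
  members of $Z$.

  (1) Any two elements $m,m'\notin U_\eta$ are kept by a single condition
  $(U,x)$ along $\eta$. This condition also keeps $x$. So $x$ gives a
  non-zero element of $M/U_\eta$ which is a multiple of both $m$ and
  $m'$.

  (2) Suppose that $m$ is non-zero in $M_Z$, and let $m'\in M$. For large
  $n$ the sets $S=Z_n$ and $T=Z'_n$ are disjoint, and (B) holds for
  $m,m'$. Hence the annihilator of $m$ in $M_Z$ differs from that of $m'$
  in $M_{Z'}$.

  (3) The lattice has countable density since $M$ is countable. To show
  that it is atomless, it suffices to find two orthogonal non-zero
  submodules in each non-zero cyclic submodule $mR\subseteq M_Z$. By (A)
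  we may assume for some $n$ that $m$ is kept by $p_s$ with $s\in Z_n$
  and is killed on $Z_n\smallsetminus\{s\}$. As $Z$ is perfect, there is
  a shortest word $t$ extending $s$ such that both sets
  $Z^i=\{\eta\in Z\mid\eta\text{ extends }ti\}$ are non-empty. All
  members of $Z$ that extend $s$ also extend $t$. Apply \eqref{eq:split}
  to the splitting of $p_t$. For $\eta\in Z$ we obtain
  $mr_i\notin U_\eta$ if and only if $\eta\in Z^i$. So
  $mr_iR\subseteq M_Z$ is non-zero and embeds into $M_{Z^i}$. Now use
  (2).
\end{proof}

\subsection*{Width}

Let $\pp(\La)$ denote the lattice of pp formulas in one free variable
for $\La$-modules. The \emph{width} of $\La$ is \emph{undefined} if
$\pp(\La)$ has a non-trivial quotient lattice in which no non-trivial
interval is a chain; see \cite[Chapter~7]{Pr2009}. We use Ziegler's
theorem \cite[7.8]{Zi1984}: if there is a superdecomposable
pure-injective $\La$-module, then the width is undefined, and the
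converse holds when $\La$ is countable.

\begin{thm}\label{th:width}
  Let $\La$ be a countable ring, or an algebra of countable dimension
  over a field $k$. The following are equivalent.
  \begin{enumerate}
  \item The width of $\La$ is undefined.
  \item The lattice $\PS(\La)$ has a principal ideal isomorphic to
    $\two^\frc\times\bfC^\frc$.
  \item There is a superdecomposable pure-injective $\La$-module.
  \end{enumerate}
  If these conditions fail, then $\PS(\La)$ is the power set of
  $\Ind\La$. If they hold and $\La$ is countable, then
  $\PS(\La)\cong\two^\frc\times\bfC^\frc$.
\end{thm}
\begin{proof}
  An injective object with non-zero atomless support is
  superdecomposable. This gives (2)~$\Rightarrow$~(3), while
  (3)~$\Rightarrow$~(1) is part of Ziegler's theorem. If (3) fails, then
  the supports of the modules in $\Ind\La$ are distinct atoms and form a
  dense set.

  Assume (1), and suppose first that $\La$ is countable. By Ziegler's
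  theorem, the purity category has a superdecomposable injective object.
  Apply Proposition~\ref{pr:cantor} to a non-zero finitely generated
  subobject, which is countable. The Cantor set contains a disjoint
  family consisting of $\frc$ singletons and $\frc$ perfect sets. This
  gives (2), and Lemma~\ref{le:absorb} yields
  $\PS(\La)\cong\bfU_{\aleph_0}$.

  Now let $\La$ have countable dimension over $k$, and choose a quotient
  $\pp(\La)\to L$ which witnesses (1). Let $k_0\subseteq k$ be a
  countable elementary subfield containing the structure constants for a
  fixed basis of $\La$, so that $\La=\La_0\otimes_{k_0}k$. The image
  $L_0$ of the lattice homomorphism $\pp(\La_0)\to\pp(\La)\to L$ is
  countable and non-trivial. For each pair $a<b$ in $L_0$ choose two
  incomparable elements of $L$ between $a$ and $b$, and enlarge $k_0$ so
  that they come from $\pp(\La_0)$. Repeating this countably often and
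  taking the union, we achieve that no non-trivial interval of $L_0$ is a
  chain. So the countable ring $\La_0$ has undefined width, and
  $\PS(\La_0)\cong\two^\frc\times\bfC^\frc$.

  Set $\C_0=\mmod(\La_0^\op)$ and choose $M\in\Mod\C_0$ with
  $\bfD(M)=\PS(\La_0)$. Extension of scalars identifies
  $\C_0\otimes_{k_0}k$ with a full subcategory of $\mmod(\La^\op)$. By
  Proposition~\ref{pr:base} and Lemma~\ref{le:restrict}(1), the lattice
  $\bfD(M)\cong\bfD(M\otimes_{k_0}k)$ is isomorphic to a principal ideal
  of $\PS(\La)$.
\end{proof}

\begin{rem}
  Non-domestic string algebras \cite{Pu2004} and tubular algebras
  \cite{HP2015} have undefined width. So they have superdecomposable
  pure-injective modules whatever the cardinality of the field. For
  string algebras this was obtained in special cases by Puninski
  \cite{Pu2008}, and for all algebraically closed fields in a recent
  preprint of Sardar \cite{Sa2026}.
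\end{rem}

\section{Tame algebras}\label{se:tame}

Let $\La$ be a finite dimensional algebra over an algebraically closed
field $k$ of cardinality $\kappa$. We include finite representation type
in the tame case. All we use about a tame algebra is that there are
countably many $\La$-$k[t]$-bimodules $N_i$, free of finite rank over
$k[t]$, such that all but countably many indecomposable finite
dimensional left modules are of the form $N_i/N_i(t-\la)$ with
$\la\in k$.

\subsection*{Countable sets of test modules}

Set $\C=\mmod(\La^\op)$. We extend each $M\in\Mod\C$ to all left modules
by letting $M(Y)$ be the colimit of the $M(C)$, where $C$ runs through
the finite dimensional submodules of $Y$. Then $M(Y)$ is exact in $M$
and preserves filtered colimits in both variables.

\begin{lem}\label{le:test}
  Let $\La$ be tame. Every non-zero object of $\Mod\C$ has a non-zero
  finitely generated subobject $M$ for which there is a countable set
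  $\X\subseteq\C$ such that no non-zero subobject of $M$ vanishes on
  $\X$.
\end{lem}
\begin{proof}
  Set $G_i=N_i\otimes_{k[t]}k(t)$. Suppose first that each non-zero
  subobject of the given object is non-zero on some $G_i$. The module
  $G_i$ is a filtered colimit of copies of $N_i$, and $N_i$ is the union
  of a sequence of finite dimensional submodules. We take for $\X$ all
  these submodules, for all $i$, and any $M$ will do.

  Otherwise there is a non-zero subobject $M=\Hom(C,-)/U$ with
  $M(G_i)=0$ for all $i$. Fix $i$. Since $\Hom(C,G_i)$ has finite
  dimension over $k(t)$, there is a finitely generated $U'\subseteq U$
  such that
  \[H:=\Hom(C,-)/U'=\Coker(\Hom(C',-)\to\Hom(C,-))\]
  vanishes on $G_i$. Each of $\Hom(C,N_i)$ and $\Hom(C',N_i)$ is the
  kernel of a matrix over $k[t]$. After inverting a non-zero polynomial
  $h$, these matrices have free cokernels, so their kernels commute with
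  base change. Thus
  \[H(N_i\otimes_{k[t]}S)\cong H(N_i[h^{-1}])\otimes_{k[t]}S\]
  for each $k[t,h^{-1}]$-module $S$. Taking $S=k(t)$ shows that the
  finitely generated $k[t,h^{-1}]$-module $H(N_i[h^{-1}])$ is torsion.
  Therefore $H$ and its quotient $M$ vanish on $N_i/N_i(t-\la)$ for all
  but finitely many $\la$. It follows that $M$ is non-zero on only
  countably many indecomposables of $\C$, and we take these for $\X$.
\end{proof}

\subsection*{The lattice of a tame algebra}

\begin{thm}\label{th:tame}
  Let $\La$ be tame. Then $\PS(\La)\cong\two^\a\times\bfC^\b$ with
  $|\Ind\La|\le\a\le\kappa^{\aleph_0}$ and $\b\le\kappa^{\aleph_0}$. If
  the width of $\La$ is defined, then $\a=|\Ind\La|$ and $\b=0$.
  Otherwise $\a,\b\ge\frc$.
\end{thm}
\begin{proof}
  By Lemma~\ref{le:test}, the lattice $\PS(\La)$ is a product of lattices
  $\bfD(M)$ for pairwise orthogonal objects $M$ as in that lemma. The
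  pair $(\X,M|_\X)$ determines $E(M)$ by Lemma~\ref{le:restrict}(2).
  Since $\X$ is countable and all values of $M$ are finite dimensional,
  there are at most $\kappa^{\aleph_0}$ such pairs up to isomorphism.

  View $M|_\X$ as a module of countable dimension over an algebra of
  countable dimension. All structure constants lie in a countable
  elementary subfield $k_0\subseteq k$. So $M|_\X=M_0\otimes_{k_0}k$ for
  a countable module $M_0$, and
  \[\bfD(M)\cong\bfD(M|_\X)\cong\bfD(M_0)\]
  by Proposition~\ref{pr:base}. This lattice has countable density, and
  the first assertion follows. The others follow from
  Theorem~\ref{th:width}, because a disjoint family of non-zero elements
  of $\bfC^\b$ has at most $\b+\aleph_0$ members.
\end{proof}

\section{Embeddings for wild algebras}\label{se:embedding}

As before, $\La$ is finite dimensional over an algebraically closed
field $k$. It is \emph{wild} if there is a $\free$-$\La$-bimodule $N$,
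free of finite rank over $\free$, such that $-\otimes N$ preserves
indecomposability and reflects isomorphism for finite dimensional
modules. By Drozd's theorem, $\La$ is either tame or wild \cite{Dr1980}.

\begin{defn}
  Let $R$ be a $k$-algebra. A faithful $k$-linear functor
  $F\colon\Mod R\to\Mod\La$ is \emph{almost full} if there are
  decompositions
  \[\Hom_\La(FY,FY')=F\Hom_R(Y,Y')\oplus\N(Y,Y')\]
  such that the $\N(Y,Y')$ form a nilpotent ideal in the full subcategory
  given by the objects $FY$.
\end{defn}

\begin{thm}\label{th:embedding}
  If $\La$ is wild, there is an almost full functor
  $\Mod\free\to\Mod\La$ which preserves products, filtered colimits, and
  finite dimensionality.
\end{thm}

The method is the reduction of projective presentations due to Drozd
\cite{Dr1980} and Crawley-Boevey \cite{CB1988}; see \cite{BSZ2009} for a
treatment that includes infinite dimensional modules. Our critical
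reductions are a special case of their critical configurations. We need
precise information about all morphisms, and so we give a complete
proof. A count of transcendence degrees allows us to avoid bocses.

\subsection*{Reductions}

Let $P_1,P_0$ be finitely generated projective $\La$-modules. We regard
\[\Ga_0=\End(P_1)\times\End(P_0)\qquad\text{and}\qquad
  B_0=\Hom(P_1,\rad P_0)\]
as subspaces of $\End(P_1\oplus P_0)$ and write $[f,b]=fb-bf$. For a
vector space $V$, each $\xi\in B_0\otimes\End_k(V)$ is a morphism
$P_1\otimes V\to P_0\otimes V$. The morphisms between two such complexes
$\xi$ and $\xi'$ are the $f\in\Ga_0\otimes\Hom_k(V,V')$ with
$f\xi=\xi'f$.

\begin{defn}
  A \emph{reduction} for $(P_1,P_0)$ is a pair $(B,b)$, with $b\in B_0$,
  for which there is a chain of subspaces
  $B_0\supsetneq B_1\supsetneq\dots\supsetneq B_n=B$ such that the spaces
  \[\Ga_i=\{f\in\Ga_0\mid[f,b]\in B_i\}\]
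  satisfy $\Ga_iB_{i+1}+B_{i+1}\Ga_i\subseteq B_{i+1}$ for $i<n$. We call
  $\Ga=\Ga_n$ its \emph{algebra}.
\end{defn}

\begin{lem}\label{le:reduction}
  Let $(B,b)$ be a reduction with algebra $\Ga$.
  \begin{enumerate}
  \item The space $\Ga$ is a subalgebra of $\Ga_0$, and $B$ is a
    $\Ga$-bimodule. If $b'\in b+B$, then $(B,b')$ is a reduction with the
    same algebra.
  \item Let $\xi\in b\otimes1+B\otimes\End_k(V)$ and
    $\xi'\in b\otimes1+B\otimes\End_k(V')$. Then each morphism
    $\xi\to\xi'$ lies in $\Ga\otimes\Hom_k(V,V')$.
  \item If $e\in\Ga$ is an idempotent commuting with $b$, then
    $(eBe,ebe)$ is a reduction for $(eP_1,eP_0)$ with algebra $e\Ga e$.
  \end{enumerate}
\end{lem}
\begin{proof}
  (1) Use induction on $i$. The identity $[fg,b]=f[g,b]+[f,b]g$ shows
  that $\Ga_{i+1}$ is a subalgebra of $\Ga_i$. It does not depend on the
  choice of $b$ in $b+B$, since $[\Ga_i,B]\subseteq B_{i+1}$.

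  (2) If a morphism $f$ lies in $\Ga_i\otimes\Hom_k(V,V')$, then
  $f\xi=\xi'f$ shows that $f(b\otimes1)-(b\otimes1)f$ lies in
  $B_{i+1}\otimes\Hom_k(V,V')$. So $f$ lies in
  $\Ga_{i+1}\otimes\Hom_k(V,V')$.

  (3) Use the spaces $eB_ie=B_i\cap eB_0e$, omitting repetitions. The
  associated algebras are the $e\Ga_ie$.
\end{proof}

\begin{defn}
  A reduction $(B,b)$ is \emph{critical} if its algebra $\Ga$ is local
  and there is a decomposition $B=k\b\oplus B'$, with $\b\neq0$ and $B'$
  a sub-bimodule containing $[\Ga,b]$, such that
  \[[\Ga,b+\la\b]\neq B'\qquad\text{for all }\la\in k.\]
\end{defn}

Note that $[\Ga,b+\la\b]\subseteq B'$ is automatic here, because the
radical of $\Ga$ annihilates $B/B'$ on both sides.

\subsection*{Counting parameters}

\begin{prop}\label{pr:count}
  Suppose that $\La$ has no critical reduction, for any pair of
  projectives. Let $\Om\supseteq k$ be algebraically closed, and let
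  $P_1\oplus P_0$ be a direct sum of $s$ indecomposables. Then each
  $\xi\in B_0\otimes\Om$ is conjugate under $(\Ga_0\otimes\Om)^\times$ to
  an element that is defined over a subfield of transcendence degree at
  most $2s$ over $k$.
\end{prop}
\begin{proof}
  For fixed projectives, the existence of a critical reduction is a first
  order statement with parameters in $k$. All finitely generated
  projective $\La\otimes\Om$-modules are defined over $k$, and the theory
  of algebraically closed fields is model complete. So $\La\otimes\Om$
  has no critical reduction. From now on we work over $\Om$.

  A \emph{stage} consists of an algebraically closed field
  $k\subseteq K\subseteq\Om$, a reduction $(B,b)$ such that $b+B$
  contains a conjugate of $\xi$, and a complete set $\bfe$ of primitive
  orthogonal idempotents of its algebra $\Ga$ which commute with $b$. We
  require that $B$, $b$, and $\bfe$ are defined over $K$. Call
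  $e\in\bfe$ \emph{rigid} if $e(b+B)e$ is a single orbit under
  conjugation by $(e\Ga e)^\times$. The \emph{weight} of the stage is
  \[\trdeg_kK+|\bfe|+|\{e\in\bfe\mid e\text{ is not rigid}\}|.\]
  There is a stage with $K=k$, $B=B_0$, and $b=0$, and its weight is at
  most $2s$. We show that for $B\neq0$ one can decrease $\dim B$ without
  increasing the weight. This proves the assertion, since $\xi$ is
  conjugate to $b$ when $B=0$.

  Write $\Ga=S\oplus J$, where $J$ is the radical and $S$ is a semisimple
  subalgebra that is defined over $K$ and contains $\bfe$. The derivation
  $[-,b]\colon S\to B$ is inner. So after changing $b$ within $b+B$ we
  may assume that $b$ commutes with $S$. Choose a maximal sub-bimodule
  $B'\subseteq B$ defined over $K$; then $JB+BJ\subseteq B'$. We may
  assume $\xi\in b+B$.

  The next stage will have a reduction $(B',b')$ with $b'\in b+B$. Its
  algebra is $\Ga'=\{f\in\Ga\mid[f,b']\in B'\}$. Any rigid $e\in\bfe$
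  that commutes with $b'$ remains rigid. Indeed, two elements of
  $e(b'+B')e$ are conjugate by a unit of $e\Ga e$, and this unit lies in
  $e\Ga'e$ by Lemma~\ref{le:reduction}.

  \emph{Case 1: $[J,b]\not\subseteq B'$.} The map
  $[-,b]\colon J\to B/B'$ is a non-zero morphism of $S$-bimodules, and
  hence surjective. For $f\in J$ we have
  \[(1+f)\xi(1+f)^{-1}=\xi+[f,\xi](1+f)^{-1}\equiv\xi+[f,b]\pmod{B'}.\]
  So $\xi$ is conjugate to an element of $b+B'$. We take $b'=b$ and keep
  $K$ and $\bfe$, which is possible since $S\subseteq\Ga'$. The weight
  does not increase.

  \emph{Case 2: $[\Ga,b]\subseteq B'$.} Choose over $K$ an $S$-bimodule
  complement $C$ of $B'$ in $B$. Then $C\cong\Hom_\Om(U,U')$ for simple
  $S$-modules $U$ and $U'$, which we take to be equal if they are
  isomorphic. The idempotents in $\bfe$ decompose $U$ and $U'$ into
  lines, and we choose bases over $K$ accordingly. Conjugating by a unit
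  of $S$ we achieve $\xi\in b+c+B'$, where $c\in C$ is a partial
  permutation matrix if $U\neq U'$, and a Jordan matrix if $U=U'$.

  Set $b'=b+c$, and let $K'$ be the algebraic closure of the field
  generated over $K$ by the entries of $c$. Then $\Ga'$ is the direct sum
  of $J$ and the centraliser of $c$ in $S$. Form $\bfe'$ by adding up
  those members of $\bfe$ which are linked by non-zero entries of $c$.
  The resulting idempotents commute with $b'$. They are primitive in
  $\Ga'$, because they correspond to the indecomposable blocks of $c$. So
  we have a new stage.

  Each idempotent contributes $1$ or $2$ to the weight. Hence adding up
  idempotents does not increase the weight, and this settles the case
  $U\neq U'$, where $K'=K$.

  Let $U=U'$. It suffices to show that each Jordan block with eigenvalue
  $\la\notin K$ lowers the contribution of the idempotents by at least
  one. No $e\in\bfe$ with $eU\neq0$ is rigid at the old stage, since
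  $(e\Ga e)^\times$ acts trivially on the affine line $e(b+B)e/eB'e$. So
  a block of size $n\ge2$ lowers the contribution from $2n$ to at most
  $2$.

  Finally, consider a block of size one, with idempotent $e$ and
  $ece=\la\b$, where $\b$ is the corresponding matrix unit. The reduction
  $(eBe,ebe)$ has a local algebra and is not critical. Therefore
  \[[eJe,ebe+\mu\b]=eB'e\]
  for some $\mu\in\Om$. This equality says that one of finitely many
  polynomials over $K$ does not vanish at $\mu$. So it also holds for the
  element $\la$, which is transcendental over $K$. Thus the unipotent
  group $1+eJe\subseteq e\Ga'e$ acts on the affine space $e(b'+B')e$, and
  the orbit map at $eb'e$ has a surjective differential. This orbit is
  therefore dense. It is also closed, as is every orbit of a unipotent
  group on an affine variety \cite{Ro1961}. So $e$ becomes rigid, and its
  contribution drops from $2$ to $1$.
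\end{proof}

\begin{cor}\label{co:critical}
  Every wild algebra has a critical reduction.
\end{cor}
\begin{proof}
  Suppose not, and let $N$ be a bimodule of rank $n$ as in the definition
  of wildness. Let $z$ be a pair of $d\times d$ matrices whose entries
  are algebraically independent over $k$, and let $\Om$ be an algebraic
  closure of $k(z)$. Each pair $z'$ of such matrices over $\Om$ gives a
  $\La\otimes\Om$-module $N(z')$ of dimension $nd$. By model
  completeness, $N(z')\cong N(z'')$ implies that $z'$ and $z''$ are
  conjugate.

  The minimal projective presentation of $N(z)$ has
  $s\le nd(1+\dim\La)$ indecomposable summands. By
  Proposition~\ref{pr:count}, the module $N(z)$ is isomorphic to one that
  is defined over a field $K$ with $\trdeg_kK\le2s$. So the constructible
  set $\{z'\mid N(z')\cong N(z)\}$ is defined over $K$. It has dimension
  at most $d^2$ and contains $z$. Therefore
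  \[2d^2=\trdeg_kk(z)\le d^2+2nd(1+\dim\La),\]
  which is false for large $d$.
\end{proof}

\subsection*{Construction of the embedding}

Fix a critical reduction $(B,b)$ with $\Ga=k\oplus J$ and
$B=k\b\oplus B'$. Choose a composition series
$B'=W_0\supset W_1\supset\cdots$ of $\Ga$-bimodules; its factors are one
dimensional. Let $j$ be maximal such that $[J,b+\la\b]+W_j=B'$ for some
$\la$. Replacing $b$ by $b+\la\b$ we may assume $\la=0$. We have
$W_j\neq0$ since the reduction is critical, and we choose
$\a\in W_j\smallsetminus W_{j+1}$. For endomorphisms $X,A$ of a vector
space $V$ set
\[\xi(X,A):=b\otimes1+\b\otimes X+\a\otimes A.\]

\begin{lem}\label{le:critical}
  Let $X$ and $X'$ be nilpotent. Each morphism
  $f\colon\xi(X,A)\to\xi(X',A')$ has the form $1\otimes f_0+g$ with
  $g\in J\otimes\Hom_k(V,V')$, where
  \[f_0X=X'f_0\qquad\text{and}\qquad f_0A-A'f_0=X'h-hX\]
  for some $h\in\Hom_k(V,V')$.
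\end{lem}
\begin{proof}
  Set $H=\Hom_k(V,V')$. The form of $f$ is given by
  Lemma~\ref{le:reduction}(2), and reading $f\xi=\xi'f$ modulo
  $B'\otimes H$ yields $f_0X=X'f_0$.

  The ring $O=k[[u,v]]$ acts on $H$ via $uh=X'h$ and $vh=hX$. Set
  $W=B'/W_{j+1}$ and consider the $O$-linear map
  \[\Theta\colon J\otimes O\longrightarrow W\otimes O,\qquad
    \Theta(w)=[w,b]+(w\b)v-(\b w)u\quad\text{for }w\in J.\]
  Since $J\a+\a J\subseteq W_{j+1}$, the equation $f\xi=\xi'f$ implies
  \begin{equation}\label{eq:Theta}
    \a\otimes(f_0A-A'f_0)+(\Theta\otimes_OH)(g)=0
    \quad\text{in }W\otimes H.
  \end{equation}
  Choose $w_1,\dots,w_j\in J$ such that the $[w_i,b]$ give a basis of
  $B'/W_j$. Then $\Theta(w_1),\dots,\Theta(w_j),\a$ is a basis of
  $W\otimes O$ by Nakayama's lemma. Let $\ell\colon W\otimes O\to O$ be
  the coefficient of $\a$. For $w\in J$, the element $\ell\Theta(w)$
  equals, up to a unit, the polynomial
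  \[\det(\Theta(w_1),\dots,\Theta(w_j),\Theta(w))\in k[u,v].\]
  This vanishes at $u=v=\la$ for all $\la\in k$, by the maximality of
  $j$. So it is divisible by $u-v$. Applying $\ell$ to \eqref{eq:Theta}
  gives $f_0A-A'f_0\in(u-v)H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:embedding}]
  We use a critical reduction, which exists by
  Corollary~\ref{co:critical}. A $\free$-module is a vector space $Y$
  with two endomorphisms $x,y$. Set $V=Y^4$ and
  \[FY:=\Coker\xi(X,A),\qquad
    X=\begin{bmatrix}0&0&0&0\\1&0&0&0\\0&0&0&0\\0&1&0&0\end{bmatrix},
    \qquad
    A=\begin{bmatrix}0&0&x&0\\0&0&0&y\\0&0&0&1\\0&0&0&0\end{bmatrix}.\]
  This defines a functor which preserves products, filtered colimits, and
  finite dimensionality.

  A morphism $\p\colon FY\to FY'$ lifts to a morphism $f=1\otimes f_0+g$
  between the presentations. We claim that $f_0$ depends only on $\p$.
  The space $T=P_0/(\rad P_0+JP_0)$ is non-zero, and $f$ induces
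  $1\otimes f_0$ on $T\otimes V$. If $\p=0$, then $f$ maps $P_0\otimes V$
  into $\rad P_0\otimes V'$, and so $f_0=0$.

  Now apply Lemma~\ref{le:critical}. The equation $f_0X=X'f_0$ forces
  \[f_0=\begin{bmatrix}p&0&0&0\\{*}&p&0&0\\{*}&0&q&0\\{*}&*&*&p
    \end{bmatrix}\]
  for linear maps $p,q\colon Y\to Y'$. So the matrix $D=f_0A-A'f_0$ has
  entries
  \[D_{34}=q-p,\qquad D_{13}=px-xq,\qquad D_{12}=0,\qquad
    D_{24}=py-yp.\]
  On the other hand, any matrix of the form $D=X'h-hX$ satisfies
  \[D_{34}=0,\qquad D_{13}=0,\qquad D_{12}+D_{24}=0.\]
  Hence $p=q$ is a morphism of $\free$-modules. The assignment
  $\rho\colon\p\mapsto p$ is linear, respects composition, and satisfies
  $\rho F=\id$. Let $\N$ be its kernel. For $\p$ in $\N$ the matrix $f_0$
  is strictly lower triangular. So a composite of four morphisms in $\N$
  has a lift with coefficients in $J$. Since $J$ is nilpotent, so is
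  $\N$.
\end{proof}

\section{Wild algebras}\label{se:wild}

Throughout this section $k$ is an algebraically closed field of
cardinality $\kappa$.

\subsection*{Endomorphism rings}

The following lemma is a variant of the classical embeddings into
$\Mod\free$; cf.\ \cite{Br1974}. We use products because pure-injectivity
has to be preserved.

\begin{lem}\label{le:free}
  Let $R$ be a $k$-algebra of dimension at most $\kappa$. There is a
  fully faithful $k$-linear functor $\Mod R\to\Mod\free$ which preserves
  products. If $R$ is finite dimensional, it can be chosen to preserve
  filtered colimits and finite dimensionality as well.
\end{lem}
\begin{proof}
  Choose generators $(r_\la)_{\la\in I}$ of $R$ with $0\in I\subseteq k$
  and $r_0=0$, taking $I$ finite if possible. Send a module $Y$ to $Y^I$,
  where $x$ and $y$ act on $m=(m_\la)$ via
  \[(mx)_\la=\la m_\la\qquad\text{and}\qquad
    (my)_\la=m_\la r_\la+m_0.\]
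  The image of $x-\la$ is the kernel of the projection onto the factor
  with index $\la$. So any morphism $Y^I\to(Y')^I$ is a product of linear
  maps $f_\la\colon Y\to Y'$. It commutes with $y$ if and only if all
  $f_\la$ equal $f_0$ and $f_0$ commutes with all $r_\la$.
\end{proof}

\begin{prop}\label{pr:transfer}
  Let $\La$ be wild and $R$ a $k$-algebra of dimension at most $\kappa$.
  There is an additive functor $F\colon\Mod R\to\Mod\La$ which preserves
  pure-injectivity and induces for each $R$-module $X$ an isomorphism
  \[\End(X)/J(\End(X))\cong\End(FX)/J(\End(FX)).\]
\end{prop}
\begin{proof}
  Compose the functors from Lemma~\ref{le:free} and
  Theorem~\ref{th:embedding}. The composite $F$ is almost full, and this
  gives the isomorphism. A module $X$ is pure-injective if and only if
  for each set $I$ there is a morphism $X^I\to X$ which restricts to the
  identity on every factor \cite[Theorem~7.1]{JL1989}. This property is
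  preserved by any additive functor that preserves products.
\end{proof}

\subsection*{The lattice of a wild algebra}

The lower bound is obtained from rings of locally constant functions.
Compare Goodearl's use of Boolean rings in
\cite[Proposition~2.12]{Kr2024}.

\begin{thm}\label{th:wild}
  Let $\La$ be wild. Then $\PS(\La)\cong\bfU_\kappa$ and
  $|\Ind\La|=2^\kappa$. A complete Boolean lattice is isomorphic to
  $\bfD(X)$ for some pure-injective $\La$-module $X$ if and only if it is
  $\kappa$-bounded.
\end{thm}
\begin{proof}
  Let $R$ be the algebra of locally constant functions from
  $T=\{0,1\}^\kappa$ to $k$; it has dimension $\kappa$. For a closed
  subset $Z\subseteq T$ let $R_Z$ be the $R$-module of locally constant
  functions on $Z$. If $Z$ and $Z'$ are disjoint, then some idempotent of
  $R$ acts as $1$ on $R_Z$ and as $0$ on $R_{Z'}$, so these modules are
  orthogonal. Each non-zero submodule of $R_Z$ contains $R_{Z'}$ for some
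  non-empty $Z'\in\Clop(Z)$. It follows that $\bfD(R_Z)$ is the
  completion of $\Clop(Z)$.

  By Stone duality, every Boolean lattice with at most $\kappa$ elements
  is of the form $\Clop(Z)$ for such a set $Z$. As $T\cong T\times T$
  contains $2^\kappa$ disjoint copies of $T$, we find disjoint closed
  sets $Z_i$ such that the $\bfD(R_{Z_i})$ are the factors in the
  definition of $\bfU_\kappa$. Then $X=E(\coprod_iR_{Z_i})$ satisfies
  $\bfD(X)\cong\bfU_\kappa$. The module $X$ is injective and hence
  pure-injective. Proposition~\ref{pr:transfer} and \eqref{eq:centre}
  give $\bfD(FX)\cong\bfU_\kappa$. Since $\PS(\La)$ is $\kappa$-bounded,
  Lemma~\ref{le:absorb} yields $\PS(\La)\cong\bfU_\kappa$. The last
  assertion follows from the same lemma, because the lattices $\bfD(X)$
  are precisely the principal ideals of $\PS(\La)$.

  The lattice $\bfU_\kappa$ has at most $2^\kappa$ atoms, so
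  $|\Ind\La|\le2^\kappa$. The one dimensional modules $R_{\{t\}}$ with
  $t\in T$ are pure-injective. Their images under $F$ have local
  endomorphism rings. They are pairwise non-isomorphic, since the sum of
  two of them has endomorphism ring $k\times k$ modulo the radical.
\end{proof}

\begin{rem}
  (1) For the $3$-Kronecker quiver the theorem holds over any field $k$,
  with $\kappa=|k|+\aleph_0$. If $k$ is infinite, replace
  Theorem~\ref{th:embedding} by the full embedding which sends $Y$ to the
  representation given by $1,x,y\colon Y\to Y$. If $k$ is finite, the
  lattice is given by Theorem~\ref{th:width}, since the width is
  undefined \cite[7.3.27]{Pr2009}, and Proposition~\ref{pr:cantor}
  provides $\frc$ indecomposables.

  (2) The Lebesgue measure algebra has cardinality $\frc$, no atoms, and
  no factor $\bfC$. So it occurs as $\bfD(X)$ over each wild complex
  algebra. It does not occur over any tame algebra, nor over any
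  countable ring.
\end{rem}

The independence of $\La$ holds already for the spectral categories.

\begin{cor}
  Any two wild $k$-algebras have equivalent pure spectral categories.
\end{cor}
\begin{proof}
  Let $\A$ and $\B$ be these categories. By
  Proposition~\ref{pr:transfer}, the endomorphism ring of a generator of
  $\A$ is also the endomorphism ring of an object of $\B$. A spectral
  category is determined by the endomorphism ring of a generator
  \cite[Satz~2.1]{GO1966}, and its localising subcategories are direct
  factors. So $\B\simeq\A\times\C$ for some $\C$, and likewise
  $\A\simeq\B\times\D$ for some $\D$. Iterating
  $\A\simeq\A\times\C\times\D$ gives a descending sequence of localising
  subcategories of $\A$, with intersection $\A_\infty$ say, and a
  decomposition $\A\simeq\A_\infty\times(\C\times\D)^\bbN$. Hence
  $\A\simeq\A\times\C\simeq\B$.
\end{proof}

\subsection*{Representation type}

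\begin{cor}
  Let $k$ be uncountable. A finite dimensional $k$-algebra $\La$ is tame
  if and only if $\PS(\La)$ is a product of lattices of countable
  density. In particular, the space $\PSpc\La$ determines whether $\La$
  is tame or wild.
\end{cor}
\begin{proof}
  The completion of the free Boolean lattice on $\aleph_1$ generators is
  a factor of $\bfU_\kappa$, and it has no non-zero principal ideal of
  countable density. Now apply Theorems~\ref{th:tame} and \ref{th:wild}.
\end{proof}

The assumption on $k$ is needed. Over a countable field,
Theorem~\ref{th:width} shows that a tubular algebra and a wild algebra
have the same lattice.

\begin{cor}\label{co:complex}
  For a finite dimensional $\bbC$-algebra $\La$ we have
  \[\PS(\La)\cong\begin{cases}
      \two^n&\text{if $\La$ is of finite type with $n$ indecomposables,}\\
      \two^\frc&\text{if $\La$ is tame of infinite type and the width is
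        defined,}\\
      \two^\frc\times\bfC^\frc&\text{if $\La$ is tame and the width is
        undefined,}\\
      \bfU_\frc&\text{if $\La$ is wild.}
    \end{cases}\]
  Moreover, $|\Ind\La|=2^\frc$ in the last case and $|\Ind\La|\le\frc$ in
  the others.
\end{cor}
\begin{proof}
  In the first case every module is a direct sum of finite dimensional
  indecomposables. The rest follows from Theorems~\ref{th:tame} and
  \ref{th:wild} and $\frc^{\aleph_0}=\frc$, once we know that
  $|\Ind\La|\ge\frc$ in the second case. By the second Brauer--Thrall
  theorem \cite{Ba1985}, some one-parameter family contains infinitely
  many isomorphism classes of indecomposables. Indecomposability and
  isomorphism are constructible conditions on the parameter, so the
  family contains $\frc$ such classes.
\end{proof}

All four cases occur, for instance for $\bbC$, the Kronecker algebra, a
tubular algebra, and the $3$-Kronecker algebra.

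\begin{rem}
  The factor $\two^\a$ contributes to the Boolean spectrum the
  Stone--\v{C}ech compactification of a discrete set of cardinality $\a$.
  For infinite $\a$ this is larger than the set of atoms, so the
  identification of the discrete part with the set of indecomposables in
  \cite{Kr2024} has to be read as a dense embedding. None of our
  arguments depends on that identification.
\end{rem}

\subsection*{Undecidability}

An \emph{interpretation functor} between module categories is given by a
pair of pp formulas together with pp-definable actions of the scalars;
see \cite[\S3]{GP2016}. The following was proved for strictly wild
algebras in \cite{Pr1996} and for finitely controlled wild algebras in
\cite[\S4]{GP2016}; a reformulation of the conjecture for cartesian
theories is treated in \cite{La2016}. As in \cite{GP2016}, the idea is
to factor out the superfluous morphisms by a pp condition.

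\begin{thm}\label{th:undecidable}
  Let $\La$ be wild and $R$ a finite dimensional $k$-algebra. There is an
  essentially surjective interpretation functor $\Mod\La\to\Mod R$. In
  particular, the theory of $\La$-modules is undecidable.
\end{thm}
\begin{proof}
  Lemma~\ref{le:free} and Theorem~\ref{th:embedding} provide an almost
  full functor $F\colon\Mod R\to\Mod\La$ which preserves products,
  filtered colimits, and finite dimensionality. The functor $\N(R,-)$ on
  $\Mod R$ is a direct summand of $\Hom_\La(FR,F-)$. So it preserves
  products and filtered colimits, and is therefore coherent
  \cite[\S2.1]{CB1998}. Thus there are a finite dimensional $R$-module
  $C$ and $u\in\N(R,C)$ such that every element of any $\N(R,Y)$ has the
  form $F(g)u$ with $g\colon C\to Y$. Since $\N$ is an ideal, this gives
  \[\N(R,Y)=\Hom_\La(FC,FY)\,u.\]
  Let $r_1,\dots,r_n$ be a basis of $R=\End_R(R)$. For a $\La$-module $M$
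  set
  \[I(M):=\Hom_\La(FR,M)\Big/\sum_i\Hom_\La(FC,M)\,u\,F(r_i).\]
  This is an $R$-module via $F$, and $I$ is an interpretation functor
  because $FR$ and $FC$ are finite dimensional. By construction
  $I(FY)\cong\Hom_R(R,Y)\cong Y$ for all $Y$.

  Each sentence $\sigma$ about $R$-modules translates effectively into a
  sentence which holds in $M$ if and only if $\sigma$ holds in $I(M)$. So
  $\sigma$ holds in all $R$-modules if and only if its translation holds
  in all $\La$-modules. It remains to take for $R$ the $3$-Kronecker
  algebra, whose theory of modules is undecidable \cite[\S17.3]{Pr1988}.
\end{proof}

We end with what remains open. Theorem~\ref{th:width} does not settle
Ziegler's question for arbitrary uncountable rings. Also, for a tame
algebra over a general algebraically closed field we have only bounded
the cardinals $\a$ and $\b$. When the width is undefined, these bounds
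give $\a=\b=\frc$ for all $\kappa\le\frc$.

\begin{probl}
  Let $\La$ be a tame algebra of undefined width over an algebraically
  closed field of cardinality $\kappa>\frc$. Which cardinals $\b$ between
  $\frc$ and $\kappa^{\aleph_0}$ can occur in Theorem~\ref{th:tame}?
\end{probl}

\end{document}
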